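# The Baum–Connes conjecture for groups acting on two-dimensional CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

If a group $\Gamma$ is non-positively curved, then the K-theory of $\ell^1(\Gamma)$ can be read off from the space on which it acts. The Baum–Connes conjecture [2] asks for the same with $C^*_r(\Gamma)$ in place of $\ell^1(\Gamma)$. As far as we know, this has been open even for the fundamental group of a finite non-positively curved 2-complex. G. Kasparov and G. Skandalis [7] showed that the assembly map is injective. Surjectivity is known when the cells are squares [6], [12] and when the group is hyperbolic [10]. V. Lafforgue [8] deduced it for groups acting on triangle buildings from the Haagerup inequality of J. Ramagge, G. Robertson and T. Steger [14]. S. Barré and M. Pichot [1] extended that inequality to CAT(0) complexes made of equilateral triangles.

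Here we prove the conjecture for all two-dimensional CAT(0) complexes with a proper cocompact action, whatever the shapes of the cells. (See §5.) One step resembles the way in which Robertson and Steger fill in regions of a triangle building [16: §§3.4, 3.5, 4.3]. Two edges forming a corner force the chambers between them, so a region grows layer by layer, and a choice arises only at a wall, where the building branches. This depends only on the girth of the links. We use the girth condition to reduce the estimation of convolution products to triangles which are unions of cells. (See §3.)

Two such triangles with a common side agree on a convex region and then branch. We cancel that region and cut the remainder along its other diagonal. This gives two new triangles, whose total area is at most that of the old pair. A single step of this kind is the argument of [14], where the new triangles are degenerate. In general they are not, and the new point is to repeat the step. The area cannot keep dividing evenly, because the part of it near one corner would double each time. (See §4.)

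The outcome is a Haagerup inequality with constant $\exp(Cr^{3/4})$. This is weaker than the rapid decay property, which we do not prove, but it is enough for Lafforgue's method.

## 1. Background.

Throughout, $X$ is a simplicial complex of dimension at most two with a piecewise Euclidean CAT(0) metric. It has finitely many shapes of cells and a bounded number of edges at each vertex. Its 2-simplices are called *faces*. The group $\Gamma$ acts on $X$ by simplicial isometries, with vertex stabilizers of bounded order. Every proper cocompact action on a CAT(0) polygonal complex has this form after subdivision. The letter $C$ denotes constants depending only on $X$ and on the bound for the stabilizers.

Let $\lambda$ be the regular representation, and let $\mathcal A(\Gamma)$ be the completion of $\mathbb C\Gamma$ in the norm $\|\lambda(|f|)\|$. This is an unconditional completion in the sense of [8]. The following results are [8: Théorème 0.0.2 and Lemme 1.7.2]. For (b) see also [13].

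**Proposition 1.1.** (a) Suppose that $\Gamma$ acts properly and isometrically on a uniformly locally finite, weakly geodesic, strongly bolic metric space. Then the assembly map is the composite of an isomorphism $K_*^\Gamma(\underline E\Gamma)\to K_*(\mathcal A(\Gamma))$ with the natural map $K_*(\mathcal A(\Gamma))\to K_*(C^*_r(\Gamma))$.

(b) If each square matrix over $\mathbb C\Gamma$ has the same spectral radius over $\mathcal A(\Gamma)$ as over $C^*_r(\Gamma)$, then the second map is an isomorphism.

The vertex set of $X$ satisfies the hypothesis of (a). It has intermediate points, and midpoints obeying the CAT(0) inequality, up to an additive constant. The remaining requirement is that, for fixed $r$ and $d(x,y)+d(z,t)\le r$, the amount by which $d(x,t)+d(y,z)$ can exceed $\sigma=d(x,z)+d(y,t)$ should tend to zero as $\sigma\to\infty$. In a CAT(0) quadrilateral the sum of the squares of the diagonals is at most that of the sides. Hence $(d(x,t)+d(y,z))^2\le\sigma^2+3r^2$, as required.

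The problem is therefore to compare spectral radii.

## 2. Sums over triangles, and the case of a tree.

A *configuration* is a vertex of $X$, a path made of geodesic segments joining vertices, or a finite tuple of configurations. For a $\Gamma$-invariant function $F\ge0$ on configurations, put
$$\sum\nolimits^\Gamma F=\sum_\omega \frac{F(\omega)}{|\Gamma_\omega|},\qquad \|F\|^2=\sum\nolimits^\Gamma F^2,$$
where $\omega$ runs over orbit representatives. Such a sum may be evaluated by first summing over the fibres of any equivariant map.

For an invariant set $\mathcal S$ of triples of configurations, let $R(\mathcal S)$ be the least constant such that
$$\sum\nolimits^\Gamma_{(s_1,s_2,s_3)\in\mathcal S} f_1(s_1)f_2(s_2)f_3(s_3)\le R(\mathcal S)\,\|f_1\|\,\|f_2\|\,\|f_3\|$$
for all invariant $f_i\ge0$ supported on finitely many orbits. Clearly $R$ is monotone and subadditive. Our object is to estimate $R(\mathcal G_r)$, where $\mathcal G_r$ consists of the triples $((y,z),(z,x),(x,y))$ formed from vertices $x,y,z$ at mutual distances at most $r$.

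A *list* attached to a configuration $s$ is a finite set depending only on $s$. Lists can always be made equivariant at the cost of a factor $C$: carry out the construction at a representative of each orbit, and take all translates. We do this without further comment.

**Lemma 2.1.** Let $\mathcal S$ and $\mathcal T$ be invariant sets of triples. Let $L_i(s)$, $i\in\mathbb Z/3$, be equivariant lists with at most $n$ elements. Say that $(s_i)\in\mathcal S$ *reduces* to $(a_i)\in\mathcal T$, with *legs* $(l_i)$, if
$$(l_{i+1},a_i,l_{i+2})\in L_i(s_i)\quad\text{for each } i.$$
Suppose that every member of $\mathcal S$ has a reduction, and that at most $m$ members reduce to any given triple with given legs. Then $R(\mathcal S)\le mn^{3/2}R(\mathcal T)$.

**Proof.** Put $F_i(u)=\max\{f_i(s):u\in L_i(s)\}$, so that $\|F_i\|^2\le n\|f_i\|^2$. The sum over $\mathcal S$ is at most
$$m\sum\nolimits^\Gamma_{(a_i)\in\mathcal T}\ \sum_{l_1,l_2,l_3}\ \prod_i F_i(l_{i+1},a_i,l_{i+2}).$$
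The inner sum is the trace of a product of three matrices. It is at most the product of their Hilbert–Schmidt norms $G_i(a_i)$, and $\|G_i\|=\|F_i\|$. $\square$

If $X$ is a tree then three vertices have a median, which lies on each of the three geodesics. Every triple thus reduces to a single vertex, with the original vertices as legs. The lemma gives $R(\mathcal G_r)\le C(1+r)^{3/2}$, which is essentially U. Haagerup's inequality [5]. Reductions of this kind go back to [14], [4] and [17].

## 3. Triangles in $X$.

The facts about diagrams that we need are collected in the appendix.

### 3.1 *Tiled triangles*

The link of a point of $X$ is a metric graph with no cycle shorter than $2\pi$. This has two consequences.

(L1) The ends of a non-backtracking path of length $\theta$ are at distance at least $\min(\theta,2\pi-\theta)$.

(L2) Points at distance less than $\pi$ are joined by a unique shortest path. A circle of length $2\pi$, or a non-backtracking path of length at most $\pi$, contains the shortest path between any two such points of it.

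A *polygon* is a reduced diagram over a subdivision of $X$ which is homeomorphic to a disc and has three or four marked boundary vertices, its *corners*. The angle at every other boundary vertex is required to be at least $\pi$. The sides are therefore geodesics for the intrinsic metric. The polygon is *tiled* if it is a diagram over $X$ itself, and it is a *triangle* if it has three corners.

The *excess* of a vertex other than a corner is its total angle minus $2\pi$ if it is interior, and minus $\pi$ if it is on the boundary. The *special* vertices are the corners and the vertices of positive excess. By Theorem A.2, the total excess of a polygon is at most $2\pi$, and that of a triangle is $\pi$ minus the sum of its corner angles.

Let $\alpha$ be the least angle of a face. Choose $\kappa>0$ so that a sum of face angles which exceeds $\pi$ or $2\pi$ does so by at least $\kappa$. Put $N=4+2\pi/\kappa$. Then a tiled polygon has at most $N$ special vertices. Any triangle has at most $N$ interior special vertices, and they map to vertices of $X$.

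**Lemma 3.1.1.** (a) Every triangle $D$ embeds in $X$. If its sides are geodesics of $X$, then $d_X\ge d_D/\sqrt2$ on $D$.

(b) Suppose that a corner of $D$ has angle at least $\alpha$, and is at distance at least $t$ from the opposite side. Then the ball of radius $t$ about it in $D$ has area at least $\alpha t^2/2$.

(c) There is $\beta\in(0,1)$ such that every face has area at most $1/\beta$, and every tiled triangle $P$ with $A$ faces has the following properties. First, $d_X\ge\beta d_P$. Secondly, the sides have lengths between $\beta\sqrt A$ and $\sqrt A/\beta$. Thirdly, each corner is at distance at least $\beta\sqrt A$ in $P$ from the opposite side.

**Proof.** (a) Consider a geodesic of $D$ passing through a vertex of excess $e$. By (L1) its image in $X$ turns there by at most $e/2$ if the vertex is interior, and by at most $e$ otherwise. The total turning is less than $\pi$, so Theorem A.3 shows that $D$ embeds.

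Now suppose that the sides are geodesics of $X$. If the geodesic makes the angle $\theta\ge\pi$ at a boundary vertex, then its image turns by at most $\theta-\pi$, by (L1). It also turns by at most $\pi+e-\theta$, since the two boundary directions are at distance at least $\pi$. So it turns by at most $e/2$. The total is now at most $\pi/2$, and Theorem A.3 applies again.

(b) Every geodesic from the corner can be prolonged until it meets the opposite side. The logarithm map therefore sends the ball onto a Euclidean sector of radius $t$, and it does not increase distances.

(c) The corner angles are at least $\alpha$. Hence the total excess is at most $\pi-3\alpha$, which gives the first assertion. The comparison angles are also at least $\alpha$, so the three sides have comparable lengths. The CAT(0) inequality, applied at the ends of one side, shows that the opposite corner is at a comparable distance from it. Finally, the area is at most that of the comparison triangle, and it is bounded below by (b). $\square$

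We label the corners of a tiled triangle $x,y,z$, and its sides
$$a=[x,z],\qquad b=[x,y],\qquad c=[z,y].$$
The triangle is determined by $(a,b,c)$, since $X$ has no 2-cycles. Each side is a geodesic of $X$ between consecutive special vertices, so it is determined by at most $N$ vertices.

Let $\mathcal T(A)$ be the set of tiled triangles with $A$ faces. Let $\mathcal T(0)$ be the set of vertices, regarded as triangles with trivial sides. A given path is a side of at most $e^{C\sqrt A}$ members of $\mathcal T(A)$, and $\sup f\le C\|f\|$ for every $f$. The Cauchy–Schwarz inequality therefore gives
$$1\le R(\mathcal T(0))\le C,\qquad R(\mathcal T(A))\le e^{C\sqrt A}\quad(A\ge1).\tag{1}$$

### 3.2 *A path nearly determines the geodesic joining its ends*

**Lemma 3.2.1.** To each edge path $p$ in $X$ of length at most $\ell$ one can attach a list of at most $(2+\ell)^C$ paths with the following property. If $p$ is the image of a path in a tiled polygon $E$, then the list contains the image of the geodesic of $E$ with the same ends.

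**Proof.** Let $\gamma_t$ be the geodesic of $E$ from $p(0)$ to $p(t)$. Its image is a broken geodesic of $X$ which breaks only at special vertices. Order the special vertices met by the $\gamma_t$ according to the first time at which they are met.

Suppose that $v$ is first met at time $t>0$. Then $\gamma_t$ is a limit of geodesics which break only at earlier vertices, so it too breaks only at those. Thus the image of $v$ lies on a geodesic of $X$ from $p(0)$ or an earlier vertex to an earlier vertex or a point of $p$. By convexity of the metric, these geodesics contain at most $C(2+\ell)^2$ vertices. Since there are at most $N$ special vertices, the result follows. $\square$

### 3.3 *Filling in corners*

Let $K$ be a finite subcomplex of $X$. Suppose that two edges of $K$ at a vertex $v$ are at distance less than $\pi$ in the link. If a face $f\not\subset K$ lies on the shortest path between them, then adding $f$ to $K$ is a *move at $v$*.

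To *fill* $K$ is to make moves for as long as possible, always taking the first available move in a fixed enumeration. Some faces may be *forbidden* in advance, and some vertices may be *blocked* along the way. Moves involving these are not available. When the first available move is at $v$, we may instead *interrupt* in one of two ways.

(i) Add some faces containing $v$, and block $v$.

(ii) Block all vertices within a prescribed distance of $v$.

The result is determined by the initial complex, the forbidden faces and the record of the interruptions. If there are at most $T$ steps and at most $n$ interruptions, then there are at most $(CT)^n$ possible results.

The point of the construction is this. If $K$ lies in a triangle $D$ and $v$ has no positive excess, then by (L2) the face added by a move at $v$ meets the interior of $D$ near $v$. So the filling follows $D$ without being told where $D$ is.

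A subcomplex $K$ of $Y\subset X$ is *closed in $Y$* if it has the following property. Whenever two edges of $K$ at a vertex are joined by a non-backtracking path of length less than $\pi$ in the link in $Y$, the faces along that path belong to $K$.

**Lemma 3.3.1.** Let $K_1,K_2,K_3$ be closed in $Y$. Let $p_i\subset K_i$ be edge paths forming a loop which is null-homotopic in $Y$. Then the $p_i$ can be replaced by paths in the $K_i$, with the same ends, which form a tiled triangle in $Y$, or a single vertex, together with three legs. Each leg is an edge path shared by two of the $p_i$.

**Proof.** Among all such paths, and all diagrams $E$ over $Y$ which they bound, minimize the number of faces and then the number of edges. Then $E$ is reduced, and no $p_i$ backtracks in $E$.

Suppose that $E$ has an angle less than $\pi$ at an inner vertex of $p_i$. The faces in that angle lie in $K_i$. Pushing $p_i$ across the first of them gives a smaller diagram, which is impossible. Each $p_i$ is therefore a geodesic of $E$, and Theorem A.1 applies. $\square$

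### 3.4 *Reduction to tiled triangles*

**Proposition 3.4.1.** For $r\ge1$,
$$R(\mathcal G_r)\le e^{Cr^{3/4}}\max_{A\le Cr^2}R(\mathcal T(A)).$$

**Proof.** We may assume that $r$ is large. Put $M=\sqrt r$, and take three vertices at mutual distances at most $r$. We shall find a member of some $\mathcal T(A)$, with $A\le Cr^2$, each of whose sides belongs to a list of size $e^{Cr^{3/4}}$ attached to the corresponding pair of vertices. Lemma 2.1 then applies, with the three vertices as legs and $m=1$.

If some vertex is within distance $13M$ of all three geodesics, we take that vertex, for which there are at most $e^{CM}$ possibilities. So assume that there is none. Subdivide $X$ to make the geodesics edge paths, and fill them with a reduced diagram. Removing its legs leaves a triangle $D\subset X$ whose sides are geodesics of $X$. Let $h_i$ be the distance in $D$ to the $i$th side, and put $h=\min h_i$.

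(A) **An inner loop.** The closed sets $\{h_i=h\}$ cover $D$, and each contains the corresponding side. They therefore have a common point $o$. By our assumption $h(o)>12M$.

Choose a generic $T\in(10M,11M)$, and let $U$ be the component of $\{h>T\}$ containing $o$. It is a disc, whose boundary is piecewise smooth and avoids the special vertices. Choose shortest segments from $\partial U$ to $\partial D$, including parts of three shortest segments from $o$ to the sides. They can be chosen not to cross, since when two meet one may follow the other. It follows that $\partial U$ consists of three consecutive arcs $\Lambda_i$, with $h_i=T$ on $\Lambda_i$.

The sets $\{h_i\le T\}$ are convex, so these arcs curve away from $U$. The Gauss–Bonnet formula for $U$ shows that their total curvature is at most $\pi$. By Theorem A.3 their length is at most $Cr$.

Cut each $\Lambda_i$ into at most $Cr^{1/4}$ pieces, each of length at most $r^{3/4}$ and curvature at most $r^{-1/4}$. Move the division points to nearby vertices of $X$, and replace the pieces by geodesics of $D$. By Theorem A.3 the new loop is null-homotopic in $\{h>8M\}$. Its $i$th part is a broken geodesic of $X$, which breaks at no more than $Cr^{1/4}+N$ vertices. These all lie within distance $13M$ of the $i$th side. The smallest subcomplex $K_i^0$ containing the $i$th part thus belongs to a list of size
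$$(e^{CM})^{Cr^{1/4}}=e^{Cr^{3/4}}.$$

Let $Y$ be the union of the simplices contained in $D$ whose distance in $X$ from $\partial D$ exceeds $4M$. By Lemma 3.1.1(a), $Y$ contains $\{h>8M\}$. So there are edge paths $p_i\subset K_i^0\subset Y$ which form a null-homotopic loop in $Y$.

(B) **Filling.** Fill $K_i^0$, with no forbidden faces. When a move is proposed at a vertex $v$ within distance $M$ of $\partial D$, block the ball of radius $3M$ about $v$ instead. When it is proposed at any other special vertex, add all the faces of $D$ at that vertex and block it.

The filling never leaves $D$, so it takes at most $Cr^2$ steps. The centres of the blocked balls are more than $3M$ apart, so there are at most $3r/M+1$ of them. There are at most $N$ other interruptions. The result $K_i$ therefore also belongs to a list of size $e^{Cr^{3/4}}$.

No blocked ball meets $Y$, so $K_i\cap Y$ is closed in $Y$. Lemma 3.3.1 gives a vertex or a tiled triangle in $Y$ whose $i$th side lies in $K_i$. That side is determined by at most $N$ vertices of $K_i$. $\square$

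## 4. Doubling a tiled triangle.

### 4.1 *Two triangles with a common side*

Fix $A\ge1$. Let $P,P'\in\mathcal T(A)$ have sides $(a,b,c)$ and $(a,b',c')$, and third corners $y$ and $y'$. Call them *compatible* if each special vertex of either which lies in the other is contained in the same faces of $P$ as of $P'$. The next lemma uses the standard device of colouring at random.

**Lemma 4.1.1.** For any weight $w\ge0$ on the members of $\mathcal T(A)$ with a given side $a$,
$$\Big(\sum_P w(P)\Big)^2\le(2A)^C\sum_{P,P'\ \mathrm{compatible}}w(P)w(P').$$

**Proof.** Let $Z(P)$ be the set of vertices of $X$ which lie in $P$ or are adjacent to a vertex of $P$. It has at most $CA$ elements. A random colouring of the vertices of $X$ with $C^2A^2$ colours is injective on $Z(P)$ with probability at least $1/2$. Fix a colouring for which the triangles with this property carry at least half the weight.

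For each such triangle, record the colours of its special vertices, and the colours of the vertices of the faces around each of them. There are at most $(2A)^C$ records.

Suppose that $P$ and $P'$ have the same record, and that a special vertex $v$ of $P$ lies in $P'$. Then $v$ and its neighbours lie in $Z(P')$, where they are determined by their colours. So $v$ has the same faces in both. Triangles with the same record are thus compatible, and the Cauchy–Schwarz inequality finishes the proof. $\square$

**Lemma 4.1.2.** Let $P\ne P'$ be compatible, and let $O$ be the component of $P\cap P'$ containing $a$. Then $O$ is a disc which is convex in both triangles. Its boundary consists of $a$, a common initial segment $[x,x^\circ]$ of $b$ and $b'$, a common initial segment $[z,z^\circ]$ of $c$ and $c'$, and an edge path $\gamma$ from $x^\circ$ to $z^\circ$. The closures $P^\circ$ and $P'^\circ$ of $P\setminus O$ and $P'\setminus O$ are tiled triangles with common side $\gamma$. They have different faces along each edge of $\gamma$.

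**Proof.** Let $v$ be a vertex of $O$. If $v$ is special for either triangle, then $O$ contains a neighbourhood of $v$ in both. Otherwise the link of $v$ in each triangle is a circle of length $2\pi$ or an arc of length $\pi$, and (L2) applies to both links. In either case $O$ is locally convex at $v$. Hence $O$ is convex in $P$ and in $P'$.

If a face of $O$ contains $v$, then the link of $v$ in $O$ is a circle or an arc. So every neighbour of $v$ in $O$ also lies in a face of $O$. Starting from the corner $x$, we see that $O$ is a surface, and hence a disc.

If $y\in O$ then compatibility gives $y=y'$. Convexity then gives $P=O=P'$, which was excluded. So neither $y$ nor $y'$ lies in $O$, and $O$ meets each of $b,b',c,c'$ in a proper initial segment.

Suppose that $b$ and $b'$ agree as far as a vertex $u$, and that the next edge $e$ of $b$ lies in $O$. If $u$ is special for either triangle, then the two triangles have the same faces at $u$, and $e$ is the next edge of $b'$. Otherwise $e$ is at distance $\pi$ from the preceding edge. It lies in the link of $u$ in $P'$, which is an arc of length $\pi$, so again it is the next edge of $b'$. By symmetry $O\cap b=O\cap b'$, and likewise $O\cap c=O\cap c'$.

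The remainder $\gamma$ of $\partial O$ runs through the interior of both triangles. Its inner vertices are not special, and $O$ has angle at most $\pi$ at each of them. So $P^\circ$ and $P'^\circ$ have angle at least $\pi$ there. Finally, a face along $\gamma$ which was common to $P^\circ$ and $P'^\circ$ would belong to $O$. $\square$

Gluing $P^\circ$ to $P'^\circ$ along $\gamma$ gives a tiled polygon $W$ with corners $x^\circ,y,z^\circ,y'$. If $O$ has $B$ faces then $W$ has $2A-2B$ faces. We do not claim that $W$ embeds in $X$.

```
                  y
                /   \
             b /  P° \ c
              /       \
   x ------ x° ---γ--- z° ------ z
              \       /
            b' \ P'° / c'
                \   /
                  y'

              Figure 4.1.1
```

### 4.2 *Cutting along the other diagonal*

Let $d$ be the geodesic of $W$ from $y$ to $y'$, regarded also as a path in $X$.

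**Lemma 4.2.1.** There are $P_1\in\mathcal T(A_1)$ and $P_2\in\mathcal T(A_2)$ lying in $W$, with no face of $W$ in common, which have the following properties.

(a) Each of $b$ and $b'$ consists of the leg $[x,x^\circ]$, followed by a side of $P_1$, followed by another leg.

(b) The triple formed by the third side of $P_1$ and these two last legs belongs to a list of size $(2A)^C$ attached to $d$.

The same holds for $P_2$, with $c,c',z$ in place of $b,b',x$. In particular $A_1+A_2+2B\le2A$.

**Proof.** The path $d$ divides $W$ into the geodesic triangles with corners $x^\circ,y,y'$ and $z^\circ,y,y'$. We treat the first. If $d$ passes through $x^\circ$, take $P_1$ to be that vertex. The last legs are then the two halves of $d$.

Otherwise remove the segments which $d$ shares with $b$ and $b'$. This leaves a triangle $D$, with corners $x^\circ$ and two vertices $u,u'$ of $d$. By Lemma 3.1.1 it embeds in $X$. Let $Y$ be the union of the simplices of $W$ contained in $D$.

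Each face of $W$ crossed by $d$ is cut by a single segment. Push the part of the face lying in $D$ onto the simplex spanned by its vertices in $D$. This is a deformation retraction of $D$ onto $Y$. It carries the third side of $D$ to an edge path $q$ from $u$ to $u'$.

We claim that $q$ belongs to a list of size $(2A)^C$ attached to $d$. At each point of $d$ between $u$ and $u'$ which is not a special vertex of $W$, the angle of $D$ is exactly $\pi$. A path of length $\pi$ in a link is determined by its ends and its initial germ. So the germ of $D$ along $d$ just before such a point determines the germ just after it. It is therefore enough to specify $u$, $u'$, the special vertices of $W$ on $d$, and the germs just after these vertices. This proves the claim.

Now fill $q$, forbidding the faces crossed by $d$. When a move is proposed at a special vertex of $W$, add instead all the faces of $Y$ at that vertex, and block it. A face which meets the interior of $D$ and is not crossed by $d$ belongs to $Y$, so the filling never leaves $Y$. There are at most $N$ interruptions. The result $K$ is closed in $Y$, and it belongs to a list of size $(2A)^C$.

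The other two sides of $D$ are closed in $Y$, since the angles along them are at least $\pi$. They meet only at $x^\circ$. Apply Lemma 3.3.1 to these two sides and $K$, and let $P_1$ be the resulting triangle or vertex. Then (a) holds.

The new path from $u$ to $u'$ lies in $K$. It consists of a piece of $b$, a side of $P_1$ and a piece of $b'$, so it is determined by at most $3N+4$ vertices of $K$. The parts of the legs beyond $u$ and $u'$ lie on $d$. This proves (b). $\square$

We call $P_1$ the *first child* of the pair. If $A_1>0$, we label it so that $x^\circ$ is its corner $x$.

**Proposition 4.2.2.** Let $\mathcal T\subset\mathcal T(A)$ be non-empty and invariant, where $A\ge1$. There are integers $A_1,A_2,B\ge0$ with $A_1+A_2+2B\le2A$, and invariant sets $\mathcal T_i\subset\mathcal T(A_i)$, such that
$$R(\mathcal T)^2\le(2A)^C\,R(\mathcal T_1)\,R(\mathcal T_2).$$
If $A_1>0$, then each member of $\mathcal T_1$ is the first child of a compatible pair in $\mathcal T$ whose overlap $O$ has $B$ faces.

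**Proof.** Let $\|f\|=\|g\|=\|h\|=1$. The Cauchy–Schwarz inequality in the variable $a$, followed by Lemma 4.1.1, gives
$$\Big(\sum\nolimits^\Gamma_{\mathcal T}f(a)g(b)h(c)\Big)^2\le(2A)^C\sum\nolimits^\Gamma_{P,P'\ \mathrm{compatible}}g(b)g(b')h(c)h(c').\tag{2}$$
By Lemma 3.2.1, the sides $b$ and $c$ leave at most $(2A)^C$ possibilities for $a$. The terms with $P=P'$ therefore contribute at most $(2A)^C$. They are accounted for by taking $A_1=A_2=0$ and $\mathcal T_1=\mathcal T_2=\mathcal T(0)$.

Divide the remaining pairs according to $(A_1,A_2,B)$, which takes at most $(2A+1)^3$ values. Fix one value. Let $\mathcal S_1$ and $\mathcal S_2$ be the sets of triples $(d,b,b')$ and $(d,c,c')$ which then occur. Let $\mathcal T_1$ and $\mathcal T_2$ be the sets of triangles $P_1$ and $P_2$ which occur. Put
$$G(d)=\sum_{(d,b,b')\in\mathcal S_1}g(b)g(b'),\qquad H(d)=\sum_{(d,c,c')\in\mathcal S_2}h(c)h(c').$$
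The contribution of these pairs to (2) is at most
$$(2A)^C\sum\nolimits^\Gamma G(d)H(d)\le(2A)^C\|G\|\,\|H\|\le(2A)^CR(\mathcal S_1)R(\mathcal S_2).$$

By Lemma 4.2.1, each member of $\mathcal S_1$ reduces to a member of $\mathcal T_1$. The lists attached to $b$ and $b'$ consist of the ways of cutting these paths into three parts. The reduction determines $b$ and $b'$, and these leave at most $(2A)^C$ possibilities for $d$, by Lemma 3.2.1 applied in $W$. So Lemma 2.1 gives $R(\mathcal S_1)\le(2A)^CR(\mathcal T_1)$. The same holds for $\mathcal S_2$.

It remains to choose the value of $(A_1,A_2,B)$ for which $R(\mathcal T_1)R(\mathcal T_2)$ is largest. $\square$

### 4.3 *The area cannot keep dividing evenly*

For a tiled triangle $P$, let $\mu_P(t)$ be the area of the part of $P$ within distance $t$ in $X$ of the corner $x$.

**Lemma 4.3.1.** There is a constant $C_0$ with the following property. Let $P_1$ be the first child of a pair with $\mu_P(t)\ge\mu$ and $\mu_{P'}(t)\ge\mu$. Put $t'=t+C_0\sqrt B$, and suppose that $t'<\beta^2\sqrt{A_1}$. Then
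$$\mu_{P_1}(t')\ge2\mu-2B/\beta.$$

**Proof.** We first show that $d_P(x,x^\circ)\le C_0\sqrt B$. The convex set $O$ contains the geodesic triangle of $P$ with corners $x,x^\circ,z$. Its comparison angle at $x$ is at most that of $P$, which is at most $\pi-2\alpha$. Also $d_P(x,x^\circ)\le\beta^{-2}d_P(x,z)$. The distance from $x$ to $[x^\circ,z]$ is at least
$$\tfrac12\big(d_P(x,x^\circ)+d_P(x,z)-d_P(x^\circ,z)\big),$$
and so is at least a fixed multiple of $d_P(x,x^\circ)$. The assertion now follows from Lemma 3.1.1(b).

The parts of $P^\circ$ and $P'^\circ$ within distance $t$ of $x$ have total area at least $2\mu-2B/\beta$. They lie within distance $t'$ of $x^\circ$ in $X$. By Lemma 3.1.1(c), applied to $P^\circ$ and $P'^\circ$, their distance from $x^\circ$ in $W$ is at most $t'/\beta<\beta\sqrt{A_1}$.

A path in $W$ from $x^\circ$ can leave $P_1$ only through the opposite side, which is at distance at least $\beta\sqrt{A_1}$. So both parts lie in $P_1$. Since $P_1$ embeds in $X$, their areas add. $\square$

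**Proposition 4.3.2.** $R(\mathcal T(A))\le C\exp(CA^{1/4})$ for all $A\ge0$.

**Proof.** Fix $\varepsilon>0$. Let $S\ge0$ be the least number such that, for all $A$,
$$\log R(\mathcal T(A))\le\varphi(A):=\log R(\mathcal T(0))+SA^{1/4}+\varepsilon A.$$
By (1) it is finite. If $S>0$ then equality holds at some $A=n_0\ge1$. We shall bound $S$ independently of $\varepsilon$. Letting $\varepsilon\to0$ then gives the result.

For $\mathcal T\subset\mathcal T(A)$, put $\Delta(\mathcal T)=\varphi(A)-\log R(\mathcal T)\ge0$. In the notation of Proposition 4.2.2,
$$\Delta(\mathcal T_1)+\Delta(\mathcal T_2)+S\big(2A^{1/4}-A_1^{1/4}-A_2^{1/4}\big)\le2\Delta(\mathcal T)+C\log2A.\tag{3}$$
All three terms on the left are non-negative.

Put $t_0=\beta^2\sqrt{n_0}/4$ and $\mu_0=\alpha t_0^2/2$. By Lemma 3.1.1, every $P\in\mathcal T(n_0)$ has $\mu_P(t_0)\ge\mu_0$. Choose $k$ such that
$$2^{k-1}\mu_0>2n_0/\beta.$$
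Then choose $\eta>0$ such that
$$k\eta\le\tfrac12,\qquad kC_0\sqrt{\eta n_0}\le t_0,\qquad 2\eta n_0/\beta\le\mu_0/2.$$
The factor $n_0$ cancels from each condition, so $k$ and $\eta$ depend only on $X$.

Start with $\mathcal U_0=\mathcal T(n_0)$, for which $\Delta(\mathcal U_0)=0$. Given $\mathcal U_j\subset\mathcal T(n_j)$, apply Proposition 4.2.2. Let $\mathcal U_{j+1}\subset\mathcal T(n_{j+1})$ be the resulting set $\mathcal T_1$, and let $B_j$ be the resulting value of $B$.

By induction from (3), both sides of (3) are at most $C2^k\log2n_0$ at each of the first $k$ steps. In particular the bracket in (3) is at most $C2^kn_0^{1/4}/S$. Suppose that $S$ exceeds a suitable constant depending only on $X$, $k$, $\eta$ and the bound for the stabilizers. Since $A_1+A_2+2B\le2A$, the strict concavity of $A^{1/4}$ then gives, successively for $j=0,\dots,k-1$,
$$|n_{j+1}-n_j|\le\eta n_0,\qquad B_j\le\eta n_0.$$
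Thus the construction does continue for $k$ steps, each $\mathcal U_j$ is non-empty, and $n_0/2\le n_j\le2n_0$.

Put $t_j=t_0+jC_0\sqrt{\eta n_0}$. Then $t_j\le2t_0<\beta^2\sqrt{n_j}$, so Lemma 4.3.1 applies at each step. It shows that every $P\in\mathcal U_k$ satisfies
$$\mu_P(t_k)\ge2^k(\mu_0-2\eta n_0/\beta)\ge2^{k-1}\mu_0>2n_0/\beta.$$
But the whole area of $P$ is at most $2n_0/\beta$. This contradiction bounds $S$. $\square$

## 5. The K-theory of $C^*_r(\Gamma)$.

Fix a vertex $o$ of $X$, and put $|\gamma|=d(o,\gamma o)$ for $\gamma\in\Gamma$.

**Theorem 5.1.** Let $X$ be a CAT(0) simplicial complex of dimension at most two, with finitely many Euclidean shapes and bounded vertex degrees. Let $\Gamma$ act on $X$ by simplicial isometries, with vertex stabilizers of bounded order.

(a) If $r\ge1$ and $f\in\mathbb C\Gamma$ is supported in $\{|\gamma|\le r\}$, then
$$\|\lambda(f)\|\le e^{Cr^{3/4}}\|f\|_2.$$

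(b) The Baum–Connes assembly map $K_*^\Gamma(\underline E\Gamma)\to K_*(C^*_r(\Gamma))$ is an isomorphism.

**Proof.** Propositions 3.4.1 and 4.3.2 give $R(\mathcal G_r)\le e^{Cr^{3/4}}$.

A function $f$ on $\Gamma$ defines an invariant function on pairs of vertices. Its value at $(\gamma o,\gamma'o)$ is the maximum of $|f|$ on $\Gamma_o\gamma^{-1}\gamma'\Gamma_o$, and it vanishes off the orbit of $o$. Its norm is at most $C\|f\|_2$. The bound for $R(\mathcal G_{2r})$ therefore gives
$$\|f*g\|_2\le e^{Cr^{3/4}}\|f\|_2\|g\|_2\tag{4}$$
whenever both $f$ and $g$ are supported in $\{|\gamma|\le r\}$.

Put $u_0=f^**f$ and $u_{j+1}=u_j*u_j$. The trace on $C^*_r(\Gamma)$ is faithful, so $\|\lambda(f)\|^2=\lim_j\|u_j\|_2^{2^{-j}}$. Since $u_j$ is supported in $\{|\gamma|\le2^{j+1}r\}$, repeated use of (4) gives
$$\|\lambda(f)\|^2\le\|f\|_2^2\,\exp\Big(C\sum_{j\ge0}2^{-j}(2^jr)^{3/4}\Big).$$
The series converges, and (a) follows.

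Now let $F$ be a square matrix over $\mathbb C\Gamma$, supported in $\{|\gamma|\le r\}$. Apply (a) to the absolute values of the entries of $F^k$. The norm of each entry in $\mathcal A(\Gamma)$ is at most $e^{C(kr)^{3/4}}$ times its $\ell^2$-norm, and hence at most $e^{C(kr)^{3/4}}\|\lambda(F)^k\|$.

Taking $k$th roots shows that the spectral radius of $F$ over $\mathcal A(\Gamma)$ is at most its spectral radius over $C^*_r(\Gamma)$. The reverse inequality is automatic. So (b) follows from Proposition 1.1. $\square$

**Corollary.** The Baum–Connes conjecture holds for every group acting properly and cocompactly on a CAT(0) polygonal complex of dimension two, and for every subgroup of such a group. If the group is torsion-free, then its reduced $C^*$-algebra has no idempotents other than $0$ and $1$.

**Proof.** The hypotheses of Theorem 5.1 pass to subgroups. The last assertion is a standard consequence of the surjectivity of the assembly map [19]. $\square$

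**Remarks.** 1. The corollary covers the fundamental groups of all finite non-positively curved 2-complexes and of all non-positively curved triangles of finite groups. It also covers the simple groups with property (T) constructed by T. Titz Mite and S. Witzel [18], which act on buildings of type $\widetilde C_2$. For property (T) in that setting see [11].

2. We have not obtained a polynomial bound in Theorem 5.1(a), and the argument says nothing about the conjecture with coefficients.

3. Dimension two is essential to the method. It is what makes the area of the two children at most that of their parents.

## Appendix: *Diagrams in CAT(0) complexes*

We recall the standard facts used above. References are [3] for CAT(0) geometry and [9] for diagrams.

A *diagram* over a 2-complex $Y$ is a finite contractible planar 2-complex with a combinatorial map to $Y$. It is *reduced* if two faces sharing an edge are never folded onto the same face. Paths in its links then map to non-backtracking paths. By van Kampen's lemma every null-homotopic edge loop in $Y$ bounds a diagram, and a diagram with the fewest faces is reduced.

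**Theorem A.1.** A reduced diagram over a subcomplex of a subdivision of $X$ is CAT(0) for the metric pulled back from $X$. In it, local geodesics are geodesics, and closed connected locally convex subsets are convex. Three geodesics joining three points either form a tripod, or bound a disc once their common initial segments have been removed.

The first assertion holds because the total angle at each interior vertex is at least $2\pi$. The others follow from the Cartan–Hadamard theorem, the uniqueness of geodesics and the Jordan curve theorem.

**Theorem A.2** (Gauss–Bonnet). If a polygon has corner angles $\theta_i$ and total excess $e$, then $\sum_i(\pi-\theta_i)=2\pi+e$.

**Theorem A.3.** Let a curve in a CAT(0) space have length $\ell$ and total curvature $\tau<\pi$. Then its ends are at distance at least $\ell\cos(\tau/2)$. Moreover it is homotopic to the geodesic joining them, within its own $\tau\ell$-neighbourhood.

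For a convex plane curve this is elementary. The general case follows from Yu. G. Reshetnyak's majorization theorem [15]. That theorem provides a convex plane region and a 1-Lipschitz map which carries its boundary, preserving length, onto the union of the curve and its chord. For a broken geodesic the angles of the plane region are at least the given angles, and other curves are treated by approximation.
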